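\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Complete vector fields on moduli spaces]{Complete vector fields on moduli spaces of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete algebraic vector fields on the $SL_2(\CC)$-moduli space of a closed surface of genus at least two. All of them come from twists along disjoint simple loops. In every rank $n\geq 3$, we show that the Goldman flow of a loop is complete if and only if the loop is a power of a simple loop.
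\end{abstract}

\maketitle

\section{Introduction}

Every loop in a closed oriented surface determines a Hamiltonian vector field on the moduli spaces of representations of the fundamental group. These fields were computed by Goldman \cite{Go1}, \cite{Go2}, following the work of Atiyah and Bott \cite{AB} and Wolpert \cite{Wo}. For a simple loop, Goldman also found the flow: it cuts a flat bundle along the loop and glues it back with a twist. This flow exists for all complex times, that is, the field is \emph{complete}. Turaev \cite{Tu}, building on \cite{Cb}, treats vector and tensor fields on moduli spaces as derivations of trace algebras and constructs them from the topology of much more general spaces. In all these works one starts with a topological object and arrives at a field. Here we prove a converse. We start with an arbitrary algebraic vector field, assume only that it is complete, and recover a system of disjoint simple loops along which it twists.

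Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$ and let $X$ be the moduli space of representations $\pi_1(\Sigma)\to SL_2(\CC)$. Write $H_\alpha$ for the Hamiltonian field of the trace of a loop~$\alpha$. Our main result (Theorem~\ref{main}) says that an algebraic vector field on~$X$ is complete if and only if it has the form
$$f_1H_{e_1}+\cdots+f_{3g-3}H_{e_{3g-3}},$$
where $e_1,\dots,e_{3g-3}$ is a pants decomposition of~$\Sigma$ and each $f_i$ is a rational function invariant under the twists along $e_1,\dots,e_i$. No compatibility with the symplectic structure is assumed. It follows that all complete fields preserve the symplectic volume. It also follows that a regular function has a complete Hamiltonian flow if and only if it is a polynomial in the traces of disjoint simple loops.

Our second result (Theorem~\ref{loops}) decides which loops have complete flows on the $GL_n(\CC)$- and $SL_n(\CC)$-moduli spaces. For $n\geq 3$ these are exactly the powers of simple loops, so Goldman's twist flows are the only complete flows of loops. For $n=2$ one has to add the loops lying in a pair of pants. We do not classify arbitrary complete fields for $n\geq 3$.

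Complete algebraic vector fields were classified on $\CC^2$ by Brunella \cite{Br}. On affine surfaces they were studied in \cite{KKL}, and on the Markov cubics in \cite{Ad}. The closest result in higher dimension known to us is due to Anders\'en \cite{An}, who used Nevanlinna theory to put the complete fields on $(\CC^*)^m$ in triangular form. Our analytic argument is in the same spirit. The discrete counterpart of our main theorem is the description of the algebraic automorphisms of~$X$ by March\'e and Simon \cite{MS}, who also recover curves from valuations. For the flows of non-simple loops on real moduli spaces see \cite{CFW}, \cite{CC}. The logarithmic behavior of the symplectic volume, which is essential below, is part of the log Calabi--Yau geometry of character varieties, see \cite{Wh}, \cite{ArB}.

Sections~\ref{prelim} and~\ref{entire} contain the algebraic and analytic tools. There we show that a complete field has to be tangent to a certain divisor at infinity. In Sections~\ref{coord} and~\ref{mainsec} we convert this divisor into curves on~$\Sigma$ and argue by induction. Section~\ref{loopsec} deals with loops in arbitrary rank.

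\section{Preliminaries}\label{prelim}

We fix our terminology concerning vector fields, moduli spaces, and valuations.

\subsection{Vector fields}\label{fields}
A \emph{vector field} on a complex affine variety~$Y$ is a derivation~$\xi$ of the algebra $\CC[Y]$. If $Y\subset\CC^N$, then $\xi$ extends to a polynomial vector field on $\CC^N$, so there is a unique local integral curve through each point of~$Y$. If $\xi$ preserves the ideal of a subvariety, then any integral curve meeting this subvariety lies in it. An integral curve is \emph{entire} if it is defined on all of~$\CC$. The field is \emph{complete} if all its integral curves are entire. It then has a holomorphic flow $\varphi:\CC\times Y\to Y$, $(t,y)\mapsto\varphi_t(y)$.

\begin{lemma}\label{basic}
Let $\xi$ be a vector field on an affine variety~$Y$.

(a) If $Y$ is irreducible and the integral curves through the points of a non-empty Zariski open set~$V$ are entire, then $\xi$ is complete.

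(b) If $\xi$ is complete and a finite morphism $Y'\to Y$ carries a vector field $\xi'$ to~$\xi$, then $\xi'$ is complete.
\end{lemma}

\begin{proof}
(a) For $f\in\CC[Y]$, the Cauchy estimates give $|\xi^kf/k!|^{1/k}\to 0$ uniformly on compact subsets of~$V$. Any $y\in Y$ lies on an irreducible curve meeting~$V$, so $y$ is the center of a holomorphic disk with boundary in~$V$. By the maximum principle the same limit holds at~$y$. Thus the Taylor series of the integral curve through~$y$ converges everywhere.

(b) A finite morphism is proper. Hence an integral curve of $\xi'$, continued along any ray from $0\in\CC$, cannot leave all compact sets in finite time.
\end{proof}

\subsection{Moduli spaces}\label{moduli}
Throughout the paper, $\Sigma$ is a closed connected oriented surface of genus $g\geq2$, $\pi=\pi_1(\Sigma)$, and $d=3g-3$. Consider the reduced affine varieties
$$M_n=\Hom(\pi,GL_n(\CC))/\!/GL_n(\CC),\qquad X_n=\Hom(\pi,SL_n(\CC))/\!/SL_n(\CC).$$
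Their coordinate algebras are generated by the traces $\tr_\alpha$ of loops~$\alpha$. Goldman's Poisson bracket \cite{Go2} is given by
\begin{equation}\label{bracket}
\{\tr_\alpha,\tr_\beta\}=\sum_{p\in\alpha\cap\beta}\varepsilon_p\,\big(\tr_{\alpha_p\beta_p}-\epsilon\tr_\alpha\tr_\beta\big).
\end{equation}
Here $\alpha,\beta$ are in general position, $\varepsilon_p$ is the intersection sign, $\alpha_p\beta_p$ is the product of the loops at~$p$, and $\epsilon=0$ on $M_n$ while $\epsilon=1/n$ on $X_n$. Set $H_f=\{f,-\}$ and $H_\alpha=H_{\tr_\alpha}$. In the language of \cite{Tu}, the field $H_\alpha$ on $M_n$ is induced by the 1-brace $[\alpha,-]$.

A \emph{multicurve} is a set of disjoint, non-contractible, pairwise non-isotopic simple closed curves in~$\Sigma$, considered up to isotopy. It may be empty. A multicurve with $d$ elements is a \emph{pants decomposition}.

Set $X=X_2$, $\OO=\CC[X]$, and $K=\CC(X)$, and fix an algebraic closure $\overline K$ of~$K$. We use the following known facts.

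(i) The variety $X$ is irreducible and normal of dimension $2d$, see \cite{Si}, \cite{BS}.

(ii) The irreducible representations form a smooth open set $X^*\subset X$ whose complement has dimension $2g\leq 2d-2$. On $X^*$ the bracket comes from an algebraic symplectic form~$\omega$, see \cite{Go1}.

(iii) The products $\prod_{e\in c}\tr_e^{k_e}$, where $c$ is a multicurve and all $k_e\geq1$, form a linear basis of~$\OO$, see \cite{PS}, \cite{CM}.

Set $\Omega=\omega^d$. The \emph{divergence} $\delta$ of a vector field $\xi$ on~$X$ is defined by $L_\xi\Omega=\delta\,\Omega$. By (i) and (ii), $\delta\in\OO$.

\subsection{Valuations}\label{valuations}
Let $L$ be a finitely generated field over~$\CC$. A \emph{divisorial valuation}~$\nu$ of~$L$ is the order of vanishing along a prime divisor of a smooth model of~$L$. We identify proportional valuations. A derivation $\xi$ of~$L$ is \emph{logarithmic} along~$\nu$ if $\nu(\xi f)\geq\nu(f)$ for all $f\in L$. This means that $\xi$ is regular and tangent to the divisor at its general point. Recall that derivations extend uniquely to algebraic extensions.

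Suppose that $L=\CC(z_1,\dots,z_m)$. Its \emph{Haar form} is $\varpi=\bigwedge_j dz_j/z_j$. For $w\in\RR^m$ and a Laurent polynomial~$Q$, let $\deg_wQ$ be the maximum of $\langle w,k\rangle$ over the monomials $z^k$ of~$Q$. Set $\deg_w(Q_1/Q_2)=\deg_wQ_1-\deg_wQ_2$ and $\deg_w0=-\infty$. For non-zero $w\in\ZZ^m$, the function $-\deg_w$ is a divisorial valuation. We call it \emph{monomial}.

\begin{lemma}\label{val}
(a) The form $\varpi$ has a simple pole along a divisorial valuation $\nu$ if and only if $\nu$ is monomial.

(b) A derivation $\sum_j a_jz_j\partial/\partial z_j$ is logarithmic along $-\deg_w$ if and only if $\deg_wa_j\leq0$ for all~$j$.

(c) Let $L\subset L'$ be any finite extension of finitely generated fields, and let $\nu'$ be a divisorial valuation of $L'$ extending~$\nu$. A top-degree form of~$L$ has a simple pole along~$\nu$ if and only if it has one along~$\nu'$. A derivation of~$L$ is logarithmic along~$\nu$ if and only if its extension is logarithmic along~$\nu'$.
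\end{lemma}

\begin{proof}
After a monomial change of variables, a monomial valuation becomes the order along $z_1=0$. This gives (b) and one half of (a). Suppose that $\varpi$ has a pole along a divisor~$E$. The forms $dz_j/z_j$ are sections of $\Omega^1(\log E)$ at a general point of~$E$, and our assumption says that they form a basis. So the dual derivations $z_j\partial/\partial z_j$ are logarithmic. Each monomial of a Laurent polynomial~$Q$ is obtained from~$Q$ by applying a polynomial in these derivations with constant coefficients. Therefore $\nu(Q)$ is the minimum of $\nu$ over the monomials of~$Q$, which proves (a). Claim (c) holds because, near a general point of the divisor, the extension is analytically isomorphic to a map $(u,y)\mapsto(u^r,y)$.
\end{proof}

\section{Entire integral curves}\label{entire}

In this section we show that a vector field with many entire integral curves is logarithmic along a monomial valuation. Surfaces play no role here.

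\subsection{Statement}
Let $Y$ be an irreducible affine variety of dimension~$m$. Let $\psi:U\to Y$ be a dominant morphism, where $U$ is Zariski open in $(\CC^*)^m$. Then $\CC(z_1,\dots,z_m)$ is a finite extension of $\CC(Y)$. A vector field $\xi$ on~$Y$ extends to a derivation $\sum_ja_jz_j\partial/\partial z_j$ of this field. Set $\delta=\sum_jz_j\,\partial a_j/\partial z_j$, so that $L_\xi\varpi=\delta\varpi$.

\begin{theor}\label{escape}
Let $\xi\neq0$ and $0\leq l\leq m$. Assume that

(i) for each non-zero $w\in\RR^m$ there is $f\in\CC[Y]$ with $\deg_wf>0$;

(ii) $\delta\in\CC[Y]$;

(iii) $z_j+z_j^{-1}\in\CC[Y]$ and $a_j=0$ for $j\leq l$;

(iv) the integral curves through the points of a non-empty open subset of $Y$ are entire.

\noindent Then there is a non-zero $w\in\ZZ^m$ such that $w_1=\cdots=w_l=0$ and $\deg_wa_j\leq0$ for all~$j$.
\end{theor}

The idea is as follows. If there is no such~$w$, then the field is exponentially fast far out in~$Y$, except on a set of exponentially small volume. A flow with entire integral curves can neither move that fast nor contract the volume enough to stay in the exceptional set.

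\subsection{Notation}
Suppose that the conclusion fails. The real solutions $w$ of the required conditions form a finite union of rational polyhedral cones, so $w=0$ is the only real solution. Choose non-zero generators $f_1,\dots,f_N$ of $\CC[Y]$. The degree of a non-zero rational function is continuous, homogeneous, and piecewise linear in~$w$. Using (i), we obtain $\kappa,C>0$ such that for all $w\in\RR^m$,
\begin{equation}\label{coercive}
\max_i\deg_wf_i\geq\kappa|w|,\qquad \max_j\deg_wa_j\geq\kappa|w|-C\sum_{j\leq l}|w_j|.
\end{equation}
Set $h=\log\max(1,|f_1|,\dots,|f_N|)$ and $\Log z=(\log|z_j|)_j\in\RR^m$.

Choose a non-zero $q\in\CC[Y]$ such that $Y^\circ=\{q\neq0\}$ is smooth and $\psi$ restricts to a finite unramified covering $U^\circ=\psi^{-1}(Y^\circ)\to Y^\circ$. The functions $z_j^{\pm1}$ are integral over $\CC[Y][1/q]$. Hence on $U^\circ$,
\begin{equation}\label{integral}
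|\Log z|\leq C\big(1+h+\max(0,-\log|q|)\big).
\end{equation}
Let $\mu$ be the measure on $Y^\circ$ obtained by pushing forward the Haar measure of $(\CC^*)^m$.

By (iv), there is a relatively compact coordinate polydisk $B\subset Y^\circ$ such that $\xi\neq0$ at its center and the integral curves define a holomorphic map $\Phi:\CC\times B\to Y$. We identify $B$ with the unit polydisk in $\CC^m$. We may assume that the density of $\mu$ on~$B$ lies between two positive constants. By (iii), the functions $z_j+z_j^{-1}$ with $j\leq l$ are constant along integral curves. So $\log|z_1|,\dots,\log|z_l|$ are bounded over the image of~$\Phi$.

Below, $M$ is a large real number, and $C,\theta$ denote positive constants which do not depend on~$M$ and may change from line to line.

\subsection{Preliminaries on Laurent polynomials}
We first estimate the volume of the set where cancellations occur.

\begin{lemma}\label{volume}
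For all large~$M$, we have $\mu\{h\leq2M\}\leq CM^m$. Moreover, there is a Borel set $Y_M\subset Y^\circ$ with $\mu(Y_M)\leq e^{-\theta M}$ and with the following property. If $y\in Y^\circ\setminus Y_M$ lies in the image of~$\Phi$ and $M/2\leq h(y)\leq2M$, then
$$|q(y)|\geq e^{-CM}\quad\text{and}\quad \max_j|a_j(z)|\geq e^{\theta M}\ \text{ for some } z\in\psi^{-1}(y).$$
\end{lemma}

\begin{proof}
Let $Q\neq0$ be a polynomial of degree $\leq D$ in each variable, where $D\geq1$, and let $\|Q\|$ be the largest modulus of its coefficients. Then
\begin{equation}\label{remez}
\int_{(S^1)^m}|Q|^{-1/(2D)}\leq C\,\|Q\|^{-1/(2D)},
\end{equation}
where $C$ depends only on $m$ and~$D$. Indeed, for $m=1$ write $Q=a\prod_i(z-\alpha_i)$. Apply H\"older's inequality and the estimates
$$\int_{S^1}|z-\alpha|^{-1/2}\leq C\max(1,|\alpha|)^{-1/2},\qquad |a|\prod_i\max(1,|\alpha_i|)\geq2^{-D}\|Q\|.$$
For $m>1$, integrate in $z_m$ first. Then apply the induction hypothesis to a coefficient of $Q$, viewed as a polynomial in $z_m$, whose norm is $\|Q\|$.

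Write the $f_i$, the function $q$, and the non-zero $a_j$ as quotients of Laurent polynomials. Fix a small $\varepsilon>0$. Let $E_M$ be the set of $z\in(\CC^*)^m$ such that one of the numerators or denominators $Q$ satisfies
$$\log|Q(z)|<\deg_wQ-\varepsilon\max(M,|w|),\qquad\text{where } w=\Log z.$$
Applying \eqref{remez} on each torus $\Log^{-1}(w)$, we see that the Haar measure of $E_M$ is at most
$$C\int_{\RR^m}e^{-\varepsilon\max(M,|w|)/(2D)}\,dw\leq e^{-\theta M}.$$
For $z\notin E_M$, each function $f$ on our list satisfies
$$\big|\log|f(z)|-\deg_wf\big|\leq\varepsilon\max(M,|w|)+C.$$

Let $z\notin E_M$ and $h(\psi(z))\leq2M$. For $\varepsilon<\kappa/2$, the first inequality in \eqref{coercive} gives $|w|\leq C_1M$, with $C_1\geq1$ independent of~$\varepsilon$. This proves the bounds on $\mu\{h\leq2M\}$ and on~$|q|$. If also $h(\psi(z))\geq M/2$, then $M/2\leq C_2|w|+\varepsilon C_1M+C$, with $C_2$ independent of~$\varepsilon$. For small $\varepsilon$ this gives $|w|\geq M/(4C_2)$. If, in addition, $\psi(z)$ lies in the image of~$\Phi$, then the second inequality in \eqref{coercive} gives
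$$\log\max_j|a_j(z)|\geq \kappa M/(4C_2)-\varepsilon C_1M-C\geq\theta M,$$
again for small~$\varepsilon$. It remains to let $Y_M$ be the set of points of $Y^\circ$ all of whose preimages lie in $E_M$.
\end{proof}

\subsection{Proof of Theorem~\ref{escape}}
By (ii), the function
$$J(t,x)=\exp\int_0^t\delta(\Phi(t',x))\,dt'$$
is holomorphic and nowhere zero on $\CC\times B$. Each map $\Phi_t=\Phi(t,-)$ is injective by the uniqueness of integral curves. Hence it carries almost all of $B$ into $Y^\circ$. If $\Phi_t(x)\in Y^\circ$, join $0$ to $t$ by a path avoiding the zeros of $q(\Phi(-,x))$ and lift the flow along this path to~$U^\circ$. Since $L_\xi\varpi=\delta\varpi$, we get $\Phi_t^*\mu=|J|^2\mu$ near~$x$. Therefore, for any $t$ and any Borel set $E\subset Y^\circ$,
\begin{equation}\label{change}
\int_{\Phi_t^{-1}(E)}|J(t,x)|^2\,d\mu(x)\leq\mu(E).
\end{equation}

For $s\geq2$, let $B_s\subset B$ be the closed polydisk of radius $1-1/s$, and set
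$$D_s=\{|t|\leq e^s\}\times B_s,\qquad M(s)=\max_{D_s}\,h\circ\Phi.$$
The integral curve through the center of $B$ is not constant, so $M(s)\geq s-C$. We use Borel's growth argument: there are arbitrarily large $s$ such that
$$M(s+\eta)\leq2M,\qquad\text{where } M=M(s),\quad \eta=M^{-1/2}.$$
Otherwise, iterating $s\mapsto s+M(s)^{-1/2}$ would give a bounded sequence on which $M(s)$ is unbounded. Fix such a large~$s$. Since $s\leq M+C$, the radii of $B_s$, $B_{s+\eta/2}$, $B_{s+\eta}$ differ by at least $\theta M^{-5/2}$.

We first bound $|J|$ from below. For $|t|\leq e^{s+\eta}$, Formula \eqref{change} and Lemma~\ref{volume} show that the integral of $|J|^2$ over $B_{s+\eta}$ is at most $CM^m$. By the mean value inequality, $\log|J(t,x)|\leq C\log M$ for these $t$ and all $x\in B_{s+\eta/2}$. For fixed~$x$, the function $C\log M-\log|J(t,x)|$ of $t$ is harmonic and non-negative, and equals $C\log M$ at $t=0$. Harnack's inequality gives
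\begin{equation}\label{jac}
\log|J|\geq-C\sqrt M\,\log M\quad\text{on } D_{s+\eta/2}.
\end{equation}

Pick a point of $D_s$ at which $|f_i\circ\Phi|=e^M$ for some~$i$. Let $\Delta_1\times\Delta_2\subset\CC\times B$ be the polydisk of radius $r=M^{-3}$ centered at this point. The concentric polydisk of radius $10r$ lies in $D_{s+\eta/2}$. On $\Delta_1\times\Delta_2$ the plurisubharmonic function $\log|f_i\circ\Phi|$ is at most $2M$, and its mean is at least~$M$. So it is at least $M/2$ on a third or more of the volume. By \eqref{change} and \eqref{jac}, the proportion of $\Delta_1\times\Delta_2$ carried by $\Phi$ into $Y_M$ is at most
$$Cr^{-2m}\exp\big(C\sqrt M\log M-\theta M\big),$$
which tends to zero. By Fubini's theorem, there are $x\in\Delta_2$ and a set $G$ filling at least a quarter of the disk $\Delta_1$ such that
$$\Phi(t,x)\in Y^\circ\setminus Y_M\quad\text{and}\quad M/2\leq h(\Phi(t,x))\leq2M\qquad\text{for all } t\in G.$$

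Set $u(t)=q(\Phi(t,x))$. Then $|u|\leq e^{CM}$ on the concentric disk $10\Delta_1$, and $|u|\geq e^{-CM}$ on~$G$. By Jensen's formula, $u$ has at most $CM$ zeros in $2\Delta_1$. The disks of radius $r/M$ around these zeros have total area at most $Cr^2/M$, so they miss some $t_0\in G$. Harnack's inequality for $CM-\log|u|$ shows that $|u|\geq e^{-CM}$, with a new~$C$, on the disk $|t-t_0|\leq r/(2M)$.

Lift the curve $\Phi(-,x)$ over this disk to a curve $z(t)$ in~$U^\circ$, taking for $z(t_0)$ the preimage provided by Lemma~\ref{volume}. By \eqref{integral}, the harmonic functions $\log|z_j(t)|$ are bounded by $CM$ on this disk. The gradient estimate for harmonic functions gives
$$|a_j(z(t_0))|=|z_j'(t_0)/z_j(t_0)|\leq CM^2/r=CM^5$$
for all~$j$. For large $M$ this contradicts Lemma~\ref{volume}. \qed

\section{Twist coordinates}\label{coord}

We recall an algebraic version of the Fenchel--Nielsen coordinates on~$X$, cf.\ \cite{Ka}, and use it to study the functions invariant under twists. Fourier expansions along twists were used in a similar way in \cite{CM}.

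\subsection{The coordinates}\label{chart}
Let $P$ be a pants decomposition with oriented curves. Let $\Lambda\subset(\CC^*)^P$ be the set of all $\lambda$ such that $\lambda_e^2\neq1$ for $e\in P$, and $\lambda_e^{\pm1}\lambda_{e'}^{\pm1}\lambda_{e''}^{\pm1}\neq1$ whenever $e,e',e''$ bound a pair of pants. For $\lambda\in\Lambda$, each pair of pants carries a unique flat $SL_2$-bundle with boundary traces $\lambda_e+\lambda_e^{-1}$. This bundle is irreducible, so its only automorphisms are $\pm1$. Its holonomy is given by two matrices
$$\begin{pmatrix}\lambda_e&1\\0&\lambda_e^{-1}\end{pmatrix},\qquad\begin{pmatrix}\lambda_{e'}&0\\ \ast&\lambda_{e'}^{-1}\end{pmatrix}$$
over the field $\CC(\lambda)$, and the three boundary holonomies can be diagonalized in $SL_2(\CC(\lambda))$. So we can glue these bundles into a flat bundle on $\Sigma$ defined over $\CC(\lambda)$. We shrink $\Lambda$ so that this bundle is defined at all its points.

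For $\tau\in(\CC^*)^P$, change the gluing along each $e$ by the automorphism acting as $\tau_e^{\pm1}$ on the eigenline with eigenvalue $\lambda_e^{\pm1}$. This gives a morphism
$$\Psi_P:\Lambda\times(\CC^*)^P\to X^*.$$
For fixed $\lambda$, its image is the set of all points where $\tr_e=\lambda_e+\lambda_e^{-1}$ for $e\in P$. A point of the image determines each $\lambda_e$ up to inversion. Once $\lambda$ is chosen, it determines each $\tau_e$ up to sign. Thus $\Psi_P$ has finite fibers and is dominant. We embed the field $L_P=\CC(\lambda,\tau)$ in $\overline K$ over~$K$.

Set $s_e=\lambda_e-\lambda_e^{-1}$ and $\Theta_e=\tau_e\,\partial/\partial\tau_e$. By \cite{Go2}, the field $H_e$ is the infinitesimal regluing along $e$ by the traceless part of the holonomy of~$e$. Replacing $\tau_e$ by $\tau_e^{-1}$ if necessary, we get
\begin{equation}\label{twist}
H_e=\tfrac12\,s_e\,\Theta_e.
\end{equation}
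So the derivation $\Theta_e$ of $\overline K$ is independent of $P$ up to sign. Since $d\tr_e=s_e\,d\lambda_e/\lambda_e$, the contraction of $\omega$ with $\Theta_e$ is $\pm2\,d\lambda_e/\lambda_e$. Hence $\Psi_P^*\omega$ is the sum of $\pm2\sum_e d\log\tau_e\wedge d\log\lambda_e$ and a combination of the forms $d\lambda_e\wedge d\lambda_{e'}$. Therefore
\begin{equation}\label{haar}
\Psi_P^*\Omega\ \text{ is a non-zero constant multiple of the Haar form of } L_P.
\end{equation}
In particular, $\Psi_P$ is \'etale. A vector field $\xi$ on $X$ thus lifts to a regular vector field
\begin{equation}\label{lift}
\xi=\sum_{e\in P}a_e\,\lambda_e\frac{\partial}{\partial\lambda_e}+\sum_{e\in P}b_e\,\Theta_e
\end{equation}
on $\Lambda\times(\CC^*)^P$. The coefficients $a_e,b_e$ and all elements of $\OO$ are Laurent polynomials in $\tau$ over $\CC(\lambda)$.

\subsection{Symmetries}
For $k\in\ZZ^P$ and $f\in\OO$, let $f_k$ be the term of $f$ containing $\tau^k$. Similarly, let $\xi_k$ be the derivation obtained from \eqref{lift} by keeping only the terms of the coefficients which contain $\tau^k$.

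\begin{lemma}\label{sym}
Let $f\in\OO$ and $A\subset\OO$. The sets $\{k\mid f_k\neq0\}$ and $\{k\mid\xi_k(A)\neq0\}$ are invariant under changing the signs of any of the coordinates of~$k$.
\end{lemma}

\begin{proof}
For general $\lambda$, the set $\Psi_P(\{\lambda\}\times(\CC^*)^P)$ does not change when we invert some of the~$\lambda_e$. So $K\cap\CC(\lambda)=\CC(\tr_e: e\in P)$. By Galois theory, for any $\varepsilon\in\{\pm1\}^P$ there is an automorphism $\sigma$ of $\overline K$ over $K$ with $\sigma(\lambda_e)=\lambda_e^{\varepsilon_e}$. It commutes with the extensions of all derivations of~$K$. By \eqref{twist}, $\sigma\Theta_e\sigma^{-1}=\varepsilon_e\Theta_e$.

Now $f=\sum f_k$ and $\xi=\sum\xi_k$ are the decompositions into joint eigenvectors of the operators $\Theta_e$ and $[\Theta_e,-]$, respectively. Such decompositions are unique. Hence $f_{\varepsilon k}=\sigma(f_k)$ and $\xi_{\varepsilon k}=\sigma\xi_k\sigma^{-1}$. Since $\sigma$ fixes $A$ pointwise, the lemma follows.
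\end{proof}

\subsection{Cutting along a multicurve}
For a multicurve $c$, set
$$\OO_c=\{f\in\OO\mid H_ef=0\ \text{ for all } e\in c\}.$$
For a pants decomposition $P\supset c$, let $L_P^c$ be the field generated by the $\lambda_e$ with $e\in P$ and the $\tau_e$ with $e\in P\setminus c$. We use these generators to define its Haar form and monomial valuations. By \eqref{twist}, $\OO_c=\OO\cap L_P^c$.

\begin{lemma}\label{cut}
(a) The algebra $\OO_c$ is generated by the traces of simple loops in $\Sigma\setminus c$. It contains the traces of all loops in $\Sigma\setminus c$ and is finitely generated.

(b) The field $L_P^c$ is a finite extension of the field of fractions of $\OO_c$.

(c) For any non-zero real weight vector $w$ on the generators of $L_P^c$, there is $f\in\OO_c$ with $\deg_wf>0$.

(d) If $P,P'\supset c$, then the Haar forms of $L_P^c$ and $L_{P'}^c$ agree in the compositum of these fields up to a non-zero constant factor.
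\end{lemma}

\begin{proof}
(a) The traces of loops in $\Sigma\setminus c$ lie in $\OO_c$ by \eqref{bracket}. The Dehn twist about $e\in P$ acts by $\tau_e\mapsto\lambda_e^{\pm1}\tau_e$, so for $e\in c$ it fixes $\OO_c$ pointwise. It also permutes the basis of Section~\ref{moduli}(iii), and a multicurve meeting $e$ essentially has an infinite orbit. Hence the elements of $\OO_c$ involve only multicurves which can be isotoped off~$c$. Finite generation follows because the $SL_2$-traces of a finitely generated group generate a finitely generated algebra.

(b) The values of the functions of $\OO_c$ at $(\lambda,\tau)$ determine $\lambda$ up to finitely many choices. They also determine the irreducible flat bundles on the components of $\Sigma\setminus c$ up to isomorphism. For given $\lambda$, these bundles determine each $\tau_e$ with $e\notin c$ up to sign. So the dominant morphism $\Lambda\times(\CC^*)^{P\setminus c}\to\Spec\OO_c$ has finite fibers.

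(c) If some $\lambda_e$ has non-zero weight, take $f=\tr_e$. Otherwise, some $\tau_e$ has non-zero weight. By (b), there are $f\in\OO_c$ and $k$ with $f_k\neq0$ and $k_e\neq0$. By Lemma~\ref{sym}, we may change the signs in $k$ so that $\tau^k$ has positive degree. Then $\deg_wf>0$.

(d) By \eqref{haar}, both forms are obtained, up to a constant factor, by contracting $\Omega$ with the derivations $\Theta_e$, $e\in c$.
\end{proof}

\subsection{Critical points of a trace}
We will need to know that the hypersurface $\tr_e=-2$ is reduced.

\begin{lemma}\label{crit}
Let $e$ be a non-contractible simple loop. The set of points of $X^*$ where $\tr_e=-2$ and $d\tr_e=0$ has codimension at least two.
\end{lemma}

\begin{proof}
Let $\rho$ be such a point. We claim that $\rho(e)=-1$. If not, the traceless part $N$ of $\rho(e)$ is nilpotent and non-zero. The vector $H_e(\rho)=0$ is, up to sign, the image of $N$ under the second map in the exact Mayer--Vietoris sequence
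$$H^0(\Sigma\setminus e;\operatorname{ad}\rho)\to H^0(e;\operatorname{ad}\rho)\to H^1(\Sigma;\operatorname{ad}\rho).$$
So for some component $S$ of $\Sigma\setminus e$, the group $\rho(\pi_1(S))$ centralizes a non-zero traceless matrix. This matrix commutes with $\rho(e)$ and is therefore a multiple of~$N$. Thus $\rho(\pi_1(S))$ is abelian, and its non-central elements have the single eigenline $\ker N$. If $e$ separates~$\Sigma$, then $e$ is a product of commutators in $\pi_1(S)$, so $\rho(e)=1$, which is false. Otherwise, $\pi$ is generated by $\pi_1(S)$ and an element $b$ with $beb^{-1}\in\pi_1(S)$. Then $\rho(b)$ preserves $\ker N$ and $\rho$ is reducible. This proves the claim.

Write $\pi_j$ for the fundamental group of the closed oriented surface of genus~$j$. For non-separating $e$, the representations with $\rho(e)=-1$ form the variety $SL_2(\CC)\times\Hom(\pi_{g-1},SL_2(\CC))$. Its dimension is $6g-6$ for $g\geq3$ and $7$ for $g=2$. For separating $e$, they form a product of two fibers over $-1$ of the maps ``product of $j$ commutators'' and ``product of $g-j$ commutators''. These maps are submersions at non-abelian tuples, so the dimension is $6g-6$. Passing to conjugacy classes of irreducible representations lowers the dimension by three. In all cases the result is at most $6g-8$.
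\end{proof}

\section{Main theorem}\label{mainsec}

\subsection{Statement}
We can now describe all complete vector fields on $X=X_2$.

\begin{theor}\label{main}
A vector field $\xi$ on $X$ is complete if and only if there are a pants decomposition $e_1,\dots,e_d$ of $\Sigma$ and rational functions $f_1,\dots,f_d$ on $X$ such that
\begin{equation}\label{triangular}
\xi=\sum_{i=1}^df_iH_{e_i}\qquad\text{and}\qquad H_{e_j}f_i=0\ \text{ for all } j\leq i.
\end{equation}
\end{theor}

For example, if a loop $\beta$ misses $e_1$, then $\tr_\beta H_{e_1}+H_{e_2}$ is complete, whether or not $\beta$ meets~$e_2$.

\begin{corol}\label{ham}
(a) Every complete vector field on $X$ preserves the volume form~$\Omega$.

(b) The Hamiltonian field of $h\in\OO$ is complete if and only if $h$ is a polynomial in the traces of disjoint simple loops.
\end{corol}

\begin{proof}
In the coordinates of $P=\{e_1,\dots,e_d\}$, the field \eqref{triangular} has $a_e=0$ and $\Theta_eb_e=0$ for all~$e$. So (a) follows from \eqref{haar}. If $H_h$ has the form \eqref{triangular}, then $H_eh=-H_h\tr_e=0$ for $e\in P$. Thus $h\in\OO_P$, and this algebra is generated by the $\tr_e$ with $e\in P$ by Lemma~\ref{cut}(a). Conversely, if $h$ is a polynomial in these traces, then $H_h=\sum_e(\partial h/\partial\tr_e)H_e$ has the form \eqref{triangular}.
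\end{proof}

We prove Theorem~\ref{main} in the remaining subsections of this section.

\subsection{Proof of Theorem~\ref{main}: beginning}
Suppose that $\xi$ has the form \eqref{triangular}. Then in \eqref{lift} all $a_e$ vanish, and $b_{e_i}$ is a regular function of $\lambda$ and $\tau_{e_{i+1}},\dots,\tau_{e_d}$. We can solve the equations $\dot\tau_{e_i}=b_{e_i}\tau_{e_i}$ successively for $i=d,\dots,1$, and the solutions are entire and nowhere zero. So the integral curves through the points of the image of $\Psi_P$ are entire. By Lemma~\ref{basic}(a), $\xi$ is complete.

From now on, $\xi$ is a complete vector field on $X$ with flow $\varphi$ and divergence~$\delta$. We call a multicurve $c$ \emph{admissible} if
$$\xi(\OO_c)\subset\OO_c,\qquad\delta\in\OO_c,\qquad\xi\tr_e=0\ \text{ for all } e\in c.$$
The empty multicurve is admissible.

\begin{lemma}\label{step}
If $c$ is admissible and $\xi(\OO_c)\neq0$, then there is an admissible multicurve $c'\supsetneq c$ such that
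\begin{equation}\label{comm}
[\Theta_e,\xi]\in\sum_{e'\in c}\overline K\,\Theta_{e'}\qquad\text{for all } e\in c'.
\end{equation}
\end{lemma}

This lemma implies the theorem. Indeed, it yields admissible multicurves $\emptyset=c_0\subsetneq c_1\subsetneq\cdots\subsetneq c_r$ with $\xi(\OO_{c_r})=0$. Extend $c_r$ to a pants decomposition~$P$. By Lemma~\ref{cut}(b), $\xi$ vanishes on $L_P^{c_r}$. So $\xi=\sum_{e\in P}b_e\Theta_e$ with $b_e=0$ for $e\notin c_r$. Number the curves of $P$ starting with those of $c_1$, continuing with those of $c_2\setminus c_1$, and so on. If $e_j\in c_p\setminus c_{p-1}$, then \eqref{comm} shows that $\Theta_{e_j}b_e=0$ for all $e\notin c_{p-1}$. Thus $\Theta_{e_j}b_{e_i}=0$ whenever $j\leq i$. By \eqref{twist}, Formula \eqref{triangular} holds with $f_i=2b_{e_i}/s_{e_i}$. These functions lie in~$K$ because the fields $H_{e_i}$ are linearly independent over~$K$.

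It remains to prove Lemma~\ref{step}.

\subsection{Construction of $c'$}\label{construct}
Let $P$ be any pants decomposition containing~$c$. Since $\xi$ preserves $\OO_c$, it preserves $L_P^c$ by Lemma~\ref{cut}(b). So in \eqref{lift} the coefficients
\begin{equation}\label{coeffs}
a_e\ \ (e\in P)\qquad\text{and}\qquad b_e\ \ (e\in P\setminus c)
\end{equation}
lie in $L_P^c$. We claim that
\begin{equation}\label{div}
\delta=\sum_{e\in P}\lambda_e\frac{\partial a_e}{\partial\lambda_e}+\sum_{e\in P\setminus c}\Theta_eb_e.
\end{equation}
By \eqref{haar}, the difference of the two sides is $\sum_{e\in c}\Theta_eb_e$. As a Laurent polynomial in the $\tau_e$ with $e\in c$, it has zero constant term. It is also independent of these variables, since $\delta\in\OO_c$. So it vanishes.

We apply Theorem~\ref{escape} to the field induced by $\xi$ on $Y=\Spec\OO_c$. The variables $z_j$ are the generators of $L_P^c$, and $z_1,\dots,z_l$ are the $\lambda_e$ with $e\in c$. Condition (i) is Lemma~\ref{cut}(c), Condition (ii) is \eqref{div}, and Condition (iii) holds by admissibility. Condition (iv) holds because $\xi$ is complete and the projection $X\to Y$ is dominant. By Lemma~\ref{val}(b), we obtain a monomial valuation $\nu$ of $L_P^c$ such that $\xi$ is logarithmic along $\nu$ and $\nu(\tr_e)\geq0$ for $e\in c$.

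Next, we find a pants decomposition $P'\supset c$ with
\begin{equation}\label{bounded}
\nu(\tr_e)\geq0\qquad\text{for all } e\in P'.
\end{equation}
We use the method of Culler and Shalen \cite{CS}. Setting $\tau_e=1$ for $e\in c$ in Section~\ref{chart}, we get a representation $\pi\to SL_2(L_P^c)$. Its trace on any loop $\alpha$ in $\Sigma\setminus c$ is $\tr_\alpha$. So $\pi$ acts on the Bruhat--Tits tree of~$\nu$, and such a loop fixes a vertex if and only if $\nu(\tr_\alpha)\geq0$.

Let $S$ be a component of $\Sigma$ cut along~$c$. Its boundary loops fix vertices. Hence there is an equivariant map from the universal cover of $S$ to the tree which sends each boundary component to a vertex and is transversal to the midpoints of the edges. The preimage of the midpoints projects to a closed 1-manifold in the interior of~$S$, possibly empty. Every loop which can be deformed off this 1-manifold fixes a vertex. Take one component from each isotopy class which is neither contractible nor peripheral, and complete these curves to a pants decomposition of~$S$. All resulting curves can be deformed off the 1-manifold. Doing this for all~$S$, we obtain~$P'$.

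Extend $\nu$ to the compositum of $L_P^c$ and $L_{P'}^c$, which is finite over both fields, and restrict it to $L_{P'}^c$. By Lemmas~\ref{val} and~\ref{cut}(d), the restriction is a monomial valuation $-\deg_w$ with $w\neq0$, and $\xi$ is logarithmic along it. From now on we use the coordinates of~$P'$, for which \eqref{div} holds as well. By \eqref{bounded}, all the $\lambda_e$ have weight zero. Let $w_e$ be the weight of $\tau_e$ for $e\in P'\setminus c$, and set
$$c'=c\cup\{e\in P'\setminus c\mid w_e\neq0\}\supsetneq c.$$

Consider the exponents $k$ such that $\tau^k$ occurs in one of the coefficients \eqref{coeffs} for~$P'$. By Lemma~\ref{val}(b), they satisfy $\sum_{e\notin c}w_ek_e\leq0$. By Lemma~\ref{cut}(b), they are exactly the $k$ with $\xi_k(\OO_c)\neq0$. By Lemma~\ref{sym}, the inequality therefore survives any change of signs in~$k$. Hence $k_e=0$ for all $e\in c'$, that is, the coefficients \eqref{coeffs} lie in $L_{P'}^{c'}$.

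This gives \eqref{comm}. It also shows that $\xi$ preserves $\OO_{c'}=\OO\cap L_{P'}^{c'}$, and, by \eqref{div}, that $\delta\in\OO_{c'}$.

\subsection{Proof of Lemma~\ref{step}: end}
It remains to show that $\xi\tr_e=0$ for $e\in c'\setminus c$. For $x\in X$, consider the entire function $u(t)=\tr_e(\varphi_t(x))$. We will prove that $u$ is constant for almost all~$x$.

If $V\subset X$ is a subvariety of codimension $\geq2$, then $\varphi(\CC\times V)$ has measure zero. So for almost all~$x$, the integral curve through $x$ misses~$V$. In particular, it lies in~$X^*$.

Now let $V$ be the subvariety where $\tr_e=-2$ and $\xi\tr_e=0$. Suppose that $V$ has a component $D$ of codimension one. By Lemma~\ref{crit}, $\tr_e+2$ is a local equation of $D$ at its general point. Hence $\xi$ preserves the ideal of~$D$, and the integral curves through points outside $D$ miss~$D$. So almost every integral curve misses~$V$. In other words, for almost all~$x$, the function $u+2$ has only simple zeros.

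Take such an $x$ in the image of $\Psi_{P'}$, with integral curve in~$X^*$. Consider the regular polyvector fields $\alpha=\bigwedge_{e'\in c}H_{e'}$ and $\beta=\alpha\wedge H_e$ on $X^*$, where $\alpha=1$ if $c=\emptyset$. They are non-zero at~$x$. By \eqref{twist} and \eqref{comm}, near $x$ we have
$$L_\xi\alpha=f\alpha,\qquad L_\xi\beta=\big(f+\xi(s_e)/s_e\big)\beta$$
for some holomorphic function~$f$. The polyvectors $(\varphi_t^*\alpha)(x)$ and $(\varphi_t^*\beta)(x)$ are entire functions of~$t$. For small~$t$, the displayed equations show that they equal $A(t)\alpha(x)$ and $B(t)\beta(x)$, where
$$B(t)/A(t)=s_e(\varphi_t(x))/s_e(x).$$
By analytic continuation, $A$ and $B$ are entire. Since $s_e^2=\tr_e^2-4$, we obtain
$$u^2-4=\big(s_e(x)\,B/A\big)^2\quad\text{on }\CC.$$
So all zeros of $u+2$ and $u-2$ have even order. Thus $u+2$ has no zeros, and $2-u=v^2$ for an entire function~$v$. This function omits the values $2$ and $-2$. By Picard's theorem, $v$ is constant, and so is~$u$. This proves Lemma~\ref{step} and Theorem~\ref{main}. \qed

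\section{Flows of loops}\label{loopsec}

We now turn to the moduli spaces of arbitrary rank.

\subsection{Statement}
Loops are considered up to free homotopy. A contractible loop counts as a simple loop.

\begin{theor}\label{loops}
Let $\gamma$ be a loop in~$\Sigma$, and consider the field $H_\gamma$ on $M_n$ or on~$X_n$.

(a) For $n=2$, this field is complete if and only if $\gamma$ can be deformed into the complement of a pants decomposition.

(b) For $n\geq3$, this field is complete if and only if $\gamma$ is a power of a simple loop.
\end{theor}

Theorem~\ref{main} will reduce the problem to loops in a pair of pants. For these loops we need a lemma on cubic surfaces.

\subsection{Preliminaries on cubic surfaces}
Let $Z\subset\CC^3$ be given by an equation
\begin{equation}\label{cubic}
z^2-p(x,y)\,z+q(x,y)=0,
\end{equation}
where $p-xy$ has degree $\leq1$ and $q-x^3-y^3$ has degree $\leq2$.

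\begin{lemma}\label{nocurve}
Let $h$ be a non-constant regular function on~$Z$. For all but finitely many $a\in\CC$, every holomorphic map $\CC\to h^{-1}(a)$ is constant.
\end{lemma}

\begin{proof}
The closure $\overline Z\subset\mathbb P^3$ meets the plane at infinity in the irreducible cubic $D=\{x^3+y^3=xyz\}$, whose only singular point is a node. The surface $\overline Z$ is smooth along~$D$; at the node this is due to the term~$z^2$. So $\overline Z$ is irreducible with isolated singularities, and hence normal. By adjunction, its smooth part carries a rational 2-form $\sigma$ with divisor~$-D$.

Choose a resolution $\widetilde Z\to\overline Z$ on which $h$ becomes a morphism to $\mathbb P^1$. We claim that $h$ has a pole along every curve $E\subset\widetilde Z$ which lies over $D$ and is a pole of~$\sigma$. As $h$ is not constant, it has a pole of some order $m\geq1$ along~$D$. The divisor $\Gamma=\operatorname{div}(h)+mD$ on $\overline Z$ is effective and does not contain~$D$, and $\Gamma\cdot D=3m$.

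Choose analytic coordinates $u,v$ at the node so that $D=\{uv=0\}$. Then $h=G/(uv)^m$, where $G$ is an equation of~$\Gamma$. A blow-up creates a new pole of $\sigma$ only if its center is a double point of the polar divisor. So, unless $E$ is the strict transform of~$D$, the order along $E$ is monomial in $u,v$, with some weights $r,s>0$. If $h$ has no pole along~$E$, then all monomials $u^iv^j$ of $G$ satisfy $ri+sj\geq m(r+s)$. Intersecting $\Gamma$ with the two branches of~$D$, we get
$$3m=\Gamma\cdot D\geq m(r+s)\Big(\frac1r+\frac1s\Big)\geq4m.$$
This contradiction proves the claim.

Let $F$ be a component of a general fiber of $h$ on~$\widetilde Z$. It is smooth, and $F\cdot F=0$. It misses the curves over the singular points of~$Z$, because $h$ is constant on them. By the claim, $F$ misses all other poles of~$\sigma$. So the canonical class has non-negative degree on~$F$, and $F$ has positive genus. Thus the components of a general curve $h^{-1}(a)\subset Z$ are smooth affine curves of positive genus. Such curves are covered by the disk.
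\end{proof}

\subsection{Proof of Theorem~\ref{loops}}
We first compare the moduli spaces. The map
$$\Hom(\pi,\CC^*)\times X_n\to M_n,\qquad(\chi,\rho)\mapsto\chi\otimes\rho$$
is finite and surjective. By \eqref{bracket}, the field $H_\gamma$ on $M_n$ lifts to the field acting by
$$\tr_\beta\mapsto\chi(\gamma)\,H_\gamma\tr_\beta,\qquad\chi(\beta)\mapsto\tfrac1n\,(\gamma\cdot\beta)\,\chi(\gamma)\tr_\gamma\,\chi(\beta).$$
Here the traces and $H_\gamma$ are taken on $X_n$, and $\gamma\cdot\beta$ is the intersection number. The function $\chi(\gamma)$ is constant along the integral curves, and the equations for $\chi$ are then linear. By Lemma~\ref{basic}(b), $H_\gamma$ is complete on $M_n$ if and only if it is complete on~$X_n$. Also, the direct sum map $M_k\times M_{n-k}\to M_n$ is finite and carries $(H_\gamma,H_\gamma)$ to~$H_\gamma$. So completeness in rank $n$ implies completeness in all smaller ranks.

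(a) By Corollary~\ref{ham}, $H_\gamma$ is complete on $X$ if and only if $\tr_\gamma\in\OO_P$ for some pants decomposition~$P$. This holds if $\gamma$ misses~$P$. Conversely, if $\tr_\gamma\in\OO_P$, then the hyperbolic length of $\gamma$ is constant along the Fenchel--Nielsen twists about the curves of~$P$. The length of a closed geodesic is strictly convex along the twist about any curve which it crosses, see \cite{Ke}. So $\gamma$ can be deformed off~$P$.

(b) The fields of the powers of simple loops generate Goldman's twist flows \cite{Go2} and are complete. Suppose that $H_\gamma$ is complete in some rank $n\geq3$ and that $\gamma$ is not a power of a simple loop. Then $H_\gamma$ is complete on $X_2$ and on~$X_3$. By (a), $\gamma$ lies in a pair of pants $S$ of a pants decomposition~$P$.

Let $\alpha,\beta$ be generators of $\pi_1(S)$ such that $\alpha,\beta,\alpha\beta$ represent the boundary curves. Fix a convex real projective structure on~$\Sigma$. Let $Z$ be the moduli space of those representations $\pi_1(S)\to SL_3(\CC)$ whose traces on $\alpha^{\pm1},\beta^{\pm1},(\alpha\beta)^{\pm1}$ are the same as for this structure. By Lawton \cite{La1}, the functions
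$$x=\tr_{\alpha\beta^{-1}},\qquad y=\tr_{\alpha^{-1}\beta},\qquad z=\tr_{\alpha\beta\alpha^{-1}\beta^{-1}}$$
identify $Z$ with a surface of the form \eqref{cubic}. By \cite[Theorem 25]{La2}, Formula \eqref{bracket} defines a Poisson bracket on $Z$ with $\{x,y\}=\pm(p-2z)\neq0$. Let $h$ be the function $\tr_\gamma$ on~$Z$. The restriction of representations to $\pi_1(S)$ carries $H_\gamma$ to~$H_h$. So the integral curve of $H_h$ through any point of $Z$ which extends to $\Sigma$ is entire.

By Goldman \cite{Go3}, the convex projective structures on $S$ with the given boundary invariants form an open 2-cell, and all of them extend to~$\Sigma$. This cell injects continuously into the set of real points of~$Z$, so it does not lie on a complex algebraic curve. Therefore the constructible set of points of $Z$ which extend to $\Sigma$ contains a non-empty Zariski open set.

Next, $h$ is not constant. Indeed, keep the invariants of the curves of $P$ fixed, and let the structure on each pair of pants leave every compact subset of its 2-cell. By the main theorem of Zhang \cite{Zh}, the Hilbert length of any non-contractible loop which is not a power of a curve of $P$ then tends to infinity. This length is proportional to the logarithm of the ratio of the extreme eigenvalues. The eigenvalues are positive with product one, so $\tr_\gamma\to\infty$.

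Since $Z$ is a surface with a non-zero bracket, it follows that $H_h\neq0$ at a general point of~$Z$. The integral curve through such a point is entire and non-constant, and lies in a general level set of~$h$. This contradicts Lemma~\ref{nocurve}. \qed

\subsection{Remark}
Theorem~\ref{loops} suggests that for $n\geq3$ as well, every complete vector field on $X_n$ is tangent to the generalized twists along some multicurve. We have not proved this. The step of our argument that has no evident analogue in higher rank is the passage from an action on a tree to the pants decomposition $P'$ in Section~\ref{construct}.

\begin{thebibliography}{CFW}

\bibitem[An]{An} E. Anders\'en, \emph{Complete vector fields on $(\CC^*)^n$.} Proc. Amer. Math. Soc. 128 (2000), 1079--1085.

\bibitem[Ad]{Ad} R. B. Andrist, \emph{Holomorphic automorphisms of Markov-type surfaces.} arXiv:2502.15101.

\bibitem[ArB]{ArB} H. Arg\"uz, P. Bousseau, \emph{Log Calabi--Yau compactifications of $SL(2,\CC)$ character varieties.} arXiv:2608.10918.

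\bibitem[AB]{AB} M. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces.} Philos. Trans. Roy. Soc. London Ser. A 308 (1983), 523--615.

\bibitem[BS]{BS} G. Bellamy, T. Schedler, \emph{Symplectic resolutions of character varieties.} Geom. Topol. 27 (2023), 51--86.

\bibitem[Br]{Br} M. Brunella, \emph{Complete polynomial vector fields on the complex plane.} Topology 43 (2004), 433--445.

\bibitem[CC]{CC} F. Camacho-Cadena, \emph{Self-intersecting curves on a pair of pants and periodic orbits of Hamiltonian flows.} arXiv:2507.19191.

\bibitem[CFW]{CFW} F. Camacho-Cadena, J. Farre, A. Wienhard, \emph{Invariant multi-functions and Hamiltonian flows for surface group representations.} arXiv:2410.05154.

\bibitem[CM]{CM} L. Charles, J. March\'e, \emph{Multicurves and regular functions on the representation variety of a surface in $SU(2)$.} Comment. Math. Helv. 87 (2012), 409--431.

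\bibitem[Cb]{Cb} W. Crawley-Boevey, \emph{Poisson structures on moduli spaces of representations.} J. Algebra 325 (2011), 205--215.

\bibitem[CS]{CS} M. Culler, P. Shalen, \emph{Varieties of group representations and splittings of 3-manifolds.} Ann. of Math. 117 (1983), 109--146.

\bibitem[Go1]{Go1} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces.} Adv. Math. 54 (1984), 200--225.

\bibitem[Go2]{Go2} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations.} Invent. Math. 85 (1986), 263--302.

\bibitem[Go3]{Go3} W. Goldman, \emph{Convex real projective structures on compact surfaces.} J. Differential Geom. 31 (1990), 791--845.

\bibitem[Ka]{Ka} Y. Kabaya, \emph{Parametrization of $PSL(2,\CC)$-representations of surface groups.} arXiv:1110.6674.

\bibitem[KKL]{KKL} S. Kaliman, F. Kutzschebauch, M. Leuenberger, \emph{Complete algebraic vector fields on affine surfaces.} arXiv:1411.5484.

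\bibitem[Ke]{Ke} S. Kerckhoff, \emph{The Nielsen realization problem.} Ann. of Math. 117 (1983), 235--265.

\bibitem[La1]{La1} S. Lawton, \emph{Generators, relations and symmetries in pairs of $3\times3$ unimodular matrices.} J. Algebra 313 (2007), 782--801.

\bibitem[La2]{La2} S. Lawton, \emph{Poisson geometry of $SL(3,\CC)$-character varieties relative to a surface with boundary.} Trans. Amer. Math. Soc. 361 (2009), 2397--2429; arXiv:math/0703251.

\bibitem[MS]{MS} J. March\'e, C.-L. Simon, \emph{Automorphisms of character varieties.} Ann. H. Lebesgue 4 (2021), 591--603.

\bibitem[PS]{PS} J. Przytycki, A. Sikora, \emph{On skein algebras and $Sl_2(\CC)$-character varieties.} Topology 39 (2000), 115--148.

\bibitem[Si]{Si} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II.} Publ. Math. IH\'ES 80 (1994), 5--79.

\bibitem[Tu]{Tu} V. Turaev, \emph{Topological constructions of tensor fields on moduli spaces.} Adv. Math. 392 (2021).

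\bibitem[Wh]{Wh} J. P. Whang, \emph{Global geometry on moduli of local systems for surfaces with boundary.} arXiv:1612.02518.

\bibitem[Wo]{Wo} S. Wolpert, \emph{The Fenchel--Nielsen deformation.} Ann. of Math. 115 (1982), 501--528.

\bibitem[Zh]{Zh} T. Zhang, \emph{The degeneration of convex $\mathbb{RP}^2$ structures on surfaces.} Proc. Lond. Math. Soc. 111 (2015), 967--1012.

\end{thebibliography}

\end{document}
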